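\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}{Condition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Gaussian limits for empirical optimal transport maps\\ in all dimensions $d\geq 3$}
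\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the optimal transport map from a reference measure to the empirical measure of an i.i.d.\ sample, for smooth positive densities on the flat torus of any dimension $d\geq3$. Its $L^2$ error is of order $n^{-1/d}$. We show that it nevertheless has Gaussian fluctuations of order $n^{-1/2}$ around its mean in a negative Sobolev space, and we find the exact threshold for this space. Smooth functionals of the transport plan are asymptotically linear, with remainder $O(n^{-1/2-1/d})$. The underlying estimate holds at all scales. It implies that the displacement in the optimal matching problem converges to the curl-free Gaussian free field at every mesoscopic scale, as conjectured by Goldman and Huesmann for $d\geq4$.
\end{abstract}

\tableofcontents

\section{Introduction}

The optimal transport map $T$ from a reference measure $Q$ to a distribution $P$ plays the role of a multivariate quantile function \cite{CGHH}. Given a sample from $P$, its simplest estimator is the optimal map $T_n$ from $Q$ to the empirical measure $P_n$. On the line, $\sqrt n(T_n-T)$ is the quantile process, and its Gaussian limit is a basic tool for inference. In dimension $d\geq3$ the $L^2$ error of $T_n$ is of order $n^{-1/d}$ \cite{MBNW}, so no such limit exists in $L^2$. We ask whether one exists in a weaker topology.

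A similar question arises in Bayesian nonparametrics. Castillo and Nickl \cite{CN} recovered Gaussian limits for posterior distributions by passing to negative Sobolev spaces. Ray \cite{Ray} showed that this is possible, in a space only logarithmically larger than the critical one, for nonlinear procedures whose resolution is set by the data. His argument separates the frequencies. The low ones follow the raw observations to within the parametric rate. The high ones need not be Gaussian, since a bound at the nonparametric rate, combined with the weights in the norm, makes them negligible. The map $T_n$ also has a resolution that nobody chooses, namely the spacing $n^{-1/d}$ of the sample, and Theorem \ref{map}, which uses these logarithmic spaces, involves a similar separation.

An example shows where the difficulty lies. Let $P=Q$ be uniform on the torus and let $a$ be smooth. Since $T_n$ pushes $Q$ to $P_n$, Taylor's formula gives
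\begin{equation}\label{example}
\int\nabla a(y)\cdot(T_ny-y)\,dy=(P_n-P)(a)+O\big(\|T_n-\mathrm{id}\|_2^2\big).
\end{equation}
This is the linearization proposed by Caracciolo et al.\ \cite{CLPS}, see also \cite{AST}. The linear term has size $n^{-1/2}$, while the bound on the remainder is $n^{-2/d}$. From dimension four onwards, \eqref{example} therefore fails to identify the law of even one Fourier coefficient of $T_n$.

The same barrier appears locally. Take the spacing of the points as the unit of length and average the displacement over a ball of radius $r$. The linear term then has size $r^{1-d/2}$. Using the regularity theory of \cite{GHO}, Goldman and Huesmann \cite{GH} bounded the remainder by $r^{-1}$. They deduced that for $d=3$, and after a renormalization for $d=2$, the displacement converges to a curl-free Gaussian free field at all mesoscopic scales. After their Theorem 1.1 they conjecture the same for $d>3$, and note that the available deterministic estimates are too weak to prove it.

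We improve the bound on the remainder from $r^{-1}$ to $r^{-d/2}$ and prove this conjecture, including its moment bounds. The method does not require uniform or equal measures. For all smooth positive densities, it shows that $\sqrt n(T_n-\E T_n)$ has a Gaussian limit in the logarithmic Sobolev space $H^{1-d/2,\delta}$ if and only if $\delta>1/2$. It also gives a central limit theorem for every smooth functional of the transport plan.

For the low frequencies we show that the quadratic remainder is concentrated around its mean. Its derivative in the sample points is described by an electrical network on the cells of $T_n$. We insert this derivative into a variance inequality which again separates frequencies, measuring the low ones in a negative Sobolev norm and the high ones in $\ell_2$. In this weak norm the response of the network is controlled by its energy, so no estimate on the Green function of the network is needed. Combining a sensitivity bound with a variance inequality is a standard strategy in stochastic homogenization \cite{GO}, and our inequality is related in spirit to the multiscale Poincar\'e inequality for particle systems in \cite{GGM}. The differentiation of the cells is familiar from numerical transport \cite{GKL,KMT}.

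Other limit theorems for transport are surveyed in \cite{BGLR}. For maps, they cover a fixed finitely supported $P$ \cite{SGK} and pointwise values of kernel-smoothed estimators on the torus \cite{MBNW2}. For the total cost, a central limit theorem when $P\neq Q$ is proved in \cite{BL}, and the fluctuations of the matching cost on the torus are the subject of the recent preprints \cite{FM,F}. The cost is the value of the minimization problem, so its first variation does not involve the variation of the minimizer. For the functionals studied here it does. To our knowledge, the limit law of $T_n$ was not known for any continuous $P$ in dimension $d\geq4$.

As in \cite{GH}, we work on the torus and keep one of the two measures continuous. We do not treat domains with boundary or two-sample matchings.

\section{Statistical setting}

\subsection{Function spaces and the transport model}

Let $\T=\R^d/\Z^d$. We identify functions and measures on $\T$ with their periodic lifts, and write $\dist$ for the distance on the torus. Put $\langle k\rangle=2+|k|$. Following \cite{CN,Ray}, let $H^{s,\delta}$ be the space of scalar or vector-valued distributions on $\T$ with
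\[
\|u\|_{H^{s,\delta}}^2=\sum_{k\in\Z^d}\langle k\rangle^{2s}(\log\langle k\rangle)^{-2\delta}|\hat u(k)|^2<\infty,
\]
and set $H^s=H^{s,0}$. For $j\geq1$, let $\Delta_j$ be the projection onto the frequencies $2^j\leq\langle k\rangle<2^{j+1}$. If a linear operator $\mathcal A$ is bounded from $H^s$ to $H^{s+t}$ for every real $s$, then
\begin{equation}\label{diagonal}
\|\Delta_j\mathcal A\Delta_k\|_{L^2\to L^2}\lesssim 2^{-jt}2^{-N|j-k|}\qquad\text{for every }N .
\end{equation}
By Schur's test, $\mathcal A$ is then bounded from $H^{s,\delta}$ to $H^{s+t,\delta}$. Constants in $\lesssim$ may depend on $d,P,Q$, on exponents and on fixed test functions, but never on the sample size or on a length scale. We fix a smooth radial probability density $\eta$ with compact support in the open unit ball, and put $\eta_r=r^{-d}\eta(\cdot/r)$.

The following is assumed throughout.

\begin{condition}\label{cond}
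The dimension is $d\geq3$, and $P,Q$ are probability measures on $\T$ with strictly positive $C^\infty$ densities.
\end{condition}

Let $\rho$ be the density of $Q$, let $X_1,\dots,X_n$ be i.i.d.\ with law $P$, and put $P_n=n^{-1}\sum_i\delta_{X_i}$. We use the periodic Brenier theorem \cite{CE}. For any target measure on $\T$ there is a convex function $\psi$ on $\R^d$, unique up to a constant, such that $\psi-|y|^2/2$ is periodic and $\nabla\psi$ pushes $Q$ to the target. This map is optimal for the cost $\dist^2$. If the target has a smooth positive density, then $\psi$ is smooth and $D^2\psi$ is uniformly positive definite.

Write $T=\nabla\psi$ and $T_n=\nabla\psi_n$ for the maps with targets $P$ and $P_n$. Then
\[
\varphi=\psi_n-\psi,\qquad v=\nabla\varphi=T_n-T
\]
are periodic. The two transport plans are given by
\[
\pi(q)=\int_\T q(Ty,y)\,dQ(y),\qquad \pi_n(q)=\int_\T q(T_ny,y)\,dQ(y).
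\]
These formulas make sense whenever $q$ is \emph{jointly periodic}, meaning that $q(x+k,y+k)=q(x,y)$ for all periods $k$.

\subsection{The linearized problem}

For periodic functions $a,u$ define
\[
\cE(a,u)=\int_\T\nabla a(Ty)\cdot\nabla u(y)\,dQ(y)=\int_\T A\nabla(a\circ T)\cdot\nabla u\,dy,\qquad A=\rho\,(D^2\psi)^{-1}.
\]
For a distribution $m$ of total mass zero, let $\cG m$ be the mean-zero solution of $\cE(a,\cG m)=m(a)$ for all smooth $a$. Equivalently, $-\Div(A\nabla\cG m)=(T^{-1})_\#m$. The coefficients are smooth and $T$ is a diffeomorphism. By classical elliptic theory, $\cG$ is bounded from $H^s$ to $H^{s+2}$ for all $s$, and for $1<p<\infty$,
\begin{equation}\label{elliptic}
\|\nabla\cG\Div f\|_p\lesssim\|f\|_p,\qquad \|D^2\cG m\|_p\lesssim\|m\|_p,\qquad \|D^2a\|_p\lesssim\|g\|_p .
\end{equation}
In the last bound $g$ has mean zero and $a$ solves $\cE(a,u)=\int gu$ for all $u$.

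Define a random matrix-valued measure $M$ by its action on matrix fields $B$:
\begin{equation}\label{stress}
M(B)=\int_\T\int_0^1(1-s)\,B\big(Ty+sv(y)\big)[v(y),v(y)]\,ds\,dQ(y).
\end{equation}
Taylor's formula for $a(T_ny)-a(Ty)$ gives the exact form of \eqref{example},
\begin{equation}\label{taylor}
(P_n-P)(a)=\cE(a,\varphi)+M(D^2a),
\end{equation}
and hence
\begin{equation}\label{decomp}
T_n-T=\nabla\cG(P_n-P)-\nabla\cG\Div\Div M .
\end{equation}
Let $\BB$ be the $P$-Brownian bridge, that is, the centred Gaussian distribution with $\Var\BB(a)=\Var_P(a)$. The candidate limit suggested by \eqref{decomp} is $\nabla\cG\BB$.

\section{Central limit results}

\subsection{The transport plan}

For $q\in C^\infty(\T\times\T)$, let $a_q$ be the smooth solution, unique up to a constant, of
\begin{equation}\label{influence}
\cE(a_q,u)=\int_\T\nabla_xq(Ty,y)\cdot\nabla u(y)\,dQ(y)\qquad\text{for all }u\in H^1 .
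\end{equation}

\begin{theorem}\label{plan}
For every $q\in C^\infty(\T\times\T)$ and $1\leq p<\infty$,
\[
\big(\E|\pi_n(q)-\E\pi_n(q)-(P_n-P)(a_q)|^p\big)^{1/p}\lesssim n^{-1/2-1/d}.
\]
In particular, $\sqrt n(\pi_n(q)-\E\pi_n(q))$ converges in law, with all moments, to $N(0,\Var_P(a_q))$. Moreover, $|\E\pi_n(q)-\pi(q)|\lesssim n^{-2/d}$.
\end{theorem}

\begin{remark}
For $d\geq4$ one cannot in general centre at $\pi(q)$. Take a smooth $q$ comparable to $\dist(x,Ty)^2$. Then $\pi(q)=0$ and $a_q$ is constant. On the other hand $\pi_n(q)\gtrsim n^{-2/d}$, because $n$ balls of radius $cn^{-1/d}$ carry at most half of the mass of $P$ when $c$ is small.
\end{remark}

\subsection{The transport map}

The next result is the counterpart for $T_n$ of the weak Bernstein--von Mises theorems in \cite{Ray}.

\begin{theorem}\label{map}
Let $\delta>1/2$. As $n\to\infty$,
\[
n\,\E\|T_n-\E T_n-\nabla\cG(P_n-P)\|_{H^{1-d/2,\delta}}^2\to0,
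\]
and $\sqrt n(T_n-\E T_n)$ converges in law to $\nabla\cG\BB$ in $H^{1-d/2,\delta}$. For $\delta\leq1/2$ the sequence $\sqrt n(T_n-\E T_n)$ is not tight in $H^{1-d/2,\delta}$.
\end{theorem}

Convergence thus holds in $H^{-s}$ exactly when $s>d/2-1$. If $P=Q$ is uniform, then $\E v$ is a translation-invariant periodic gradient. In that case $\E T_n=T$, and the limit is centred at the true map in every dimension.

\subsection{The remainder at all scales}\label{micro section}

The estimates behind these theorems are simplest to state in \emph{microscopic units}. Put $L=n^{1/d}$ and $\Lambda=\R^d/L\Z^d$. Dilate space by $L$ and multiply masses by $n$. The empirical measure becomes $\mu=\sum_{i\leq n}\delta_{x_i}$ with $x_i=LX_i$. The measures $P$ and $Q$ now have mass $n$, and their densities are bounded above and below uniformly in $n$. The potential $\psi$ becomes $L^2\psi(\cdot/L)$, and likewise for $\psi_n$.

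We keep the symbols $T,T_n,\varphi,v,\pi_n,\cE,\cG,M$ for the objects defined by the same formulas on $\Lambda$. The bi-Lipschitz constants of $T$ and the constants in \eqref{elliptic} do not change. We write $\|\cdot\|_p$ for the $L^p$ norm under the uniform \emph{probability} on $\Lambda$, and
\[
\tn{u}_p=(\E\|u\|_p^p)^{1/p}.
\]

\begin{proposition}\label{moments}
In microscopic units, $\tn{v}_p+\tn{\eta*|M|}_p\lesssim1$ for every $1\leq p<\infty$.
\end{proposition}

In the original units the first bound reads $\E\|T_n-T\|_p^p\lesssim n^{-p/d}$. For uniform measures, bounds of this kind come from large-scale regularity theory \cite{GH,GHO,GKT}. We give a direct proof, since we need general $P$ and $Q$.

The main estimate concerns functionals of the plan that are localized in a ball of radius $r$.

\begin{theorem}\label{core}
Work in microscopic units and let $r\geq1$. Let $(q_z)_{z\in\Lambda}$ be a measurable family of jointly periodic $C^1$ functions such that
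\begin{equation}\label{local}
|\nabla_xq_z(x,y)|\leq(1+|x-Ty|)^2\,1\{\dist(Ty,z)\leq r+|x-Ty|\}.
\end{equation}
Put $F(z)=\pi_n(q_z)$. Then for every $1\leq p<\infty$,
\[
\tn{F-\E F}_p\lesssim r^{d/2+1}.
\]
\end{theorem}

The principal example is $F(z)=M(B(\cdot-z))$, where $B$ is supported in $\{\dist(\cdot,0)\leq r\}$ and $|B|+|\nabla B|\leq1$. By \eqref{stress}, it satisfies \eqref{local} up to a constant factor. Proposition \ref{moments} alone would bound this functional by $r^d$.

\section{Applications}

\subsection{Normal approximation and weak-norm balls}

Theorems \ref{plan} and \ref{map} quantify the sampling error of weighted averages of the empirical quantile map, one at a time and simultaneously.

\begin{corollary}\label{berry}
If $\sigma_q^2=\Var_P(a_q)>0$, then for every $\epsilon>0$ the Kolmogorov distance between the law of $\sqrt n(\pi_n(q)-\E\pi_n(q))$ and $N(0,\sigma_q^2)$ is $O(n^{-1/d+\epsilon})$. For $\delta>1/2$ and $t>0$,
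\[
\P\big(\|T_n-\E T_n\|_{H^{1-d/2,\delta}}\leq t/\sqrt n\big)\to\P\big(\|\nabla\cG\BB\|_{H^{1-d/2,\delta}}\leq t\big).
\]
\end{corollary}

\begin{proof}
Apply the Berry--Esseen theorem to $\sqrt n(P_n-P)(a_q)$. By Theorem \ref{plan} and Markov's inequality, the rescaled remainder exceeds $n^{-1/d+\epsilon}$ with probability $O(n^{-p\epsilon})$ for every $p$. This proves the first claim. The second follows from Theorem \ref{map}, since the norm of a non-zero centred Gaussian variable in a Hilbert space has no atoms.
\end{proof}

\subsection{The displacement in the optimal matching problem}

Let $P=Q$ be uniform. In microscopic units, define for periodic vector fields $f$
\[
J(f)=\int_\Lambda f(T_ny)\cdot(T_ny-y)\,dy .
\]

\begin{proposition}\label{linearization}
Let $f$ be a smooth vector field supported in the unit ball and let $1\leq r\leq L/4$. Let $f_r$ be the periodization of $f(\cdot/r)$, and let $g_r$ be the mean-zero periodic solution of $\Delta g_r=\Div f_r$. For every $1\leq p<\infty$,
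\[
(\E|J(f_r)-\mu(g_r)|^p)^{1/p}\lesssim r^{d/2},\qquad (\E|\mu(g_r)|^p)^{1/p}\lesssim r^{d/2+1}.
\]
\end{proposition}

Dividing by $r^d$ gives the error $r^{-d/2}$ announced in the introduction. It is smaller than the size of the linear term by a factor $r$, uniformly in $L$.

We now recall the setting of \cite{GH}. Place $(RK)^d$ independent uniform points, each of mass $R^{-d}$, on the torus of side $K$. Let $\pi^{R,K}$ be the periodic lift of their optimal coupling with Lebesgue measure, and put
\[
Z^{R,K}(f)=R^{d/2}\int f(x)\cdot(y-x)\,d\pi^{R,K}(x,y),\qquad f\in C_c^\infty(\R^d;\R^d).
\]
Let $B_\varrho$ be the centred ball of radius $\varrho$. The $W^{-\gamma,p}(B_\varrho)$ norm of a distribution is its supremum over $f\in C_c^\infty(B_\varrho)$ with $\|f\|_{W^{\gamma,p'}}\leq1$, where $1/p+1/p'=1$. The \emph{curl-free Gaussian free field} is the centred Gaussian distribution whose value at $f$ has variance $\|\Delta^{-1}\Div f\|_{L^2(\R^d)}^2$.

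\begin{theorem}\label{GFF}
Let $d\geq3$, $2\leq p<\infty$, $\gamma>d(1-1/p)$ and $\varrho\geq1$. Along any sequence with $R,K\to\infty$, the field $Z^{R,K}$ converges in law in $W^{-\gamma,p}(B_\varrho)$ to the curl-free Gaussian free field, and all moments of $\|Z^{R,K}\|_{W^{-\gamma,p}(B_\varrho)}$ remain bounded.
\end{theorem}

The case $d=3$ is Theorem 1.1 of \cite{GH}, and the case $d\geq4$ is the conjecture made there. No relation between $R$ and $K$ is required.

\section{Proofs}

We may assume that $n$ is large. Microscopic units are used except in Section \ref{macro proofs}. The auxiliary lemmas are proved in Section \ref{technical}.

\subsection{Proof of the moment bounds (Proposition \ref{moments})}

We split the potential into its linear part and a remainder $w$. Elliptic theory bounds $w$ by $|v|^2$. A comparison with a second transport map then bounds $|v|^2$ by a power of $w$ smaller than one.

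\medskip\noindent\emph{The linear part.}
Let $h=\cG(\eta*(\mu-P))$ and $w=\varphi-h$, with the constant in $\psi_n$ chosen so that $w$ has mean zero. The Green function $G_L$ of the Laplacian on $\Lambda$ satisfies
\begin{equation}\label{green}
|D^kG_L(x)|\lesssim\dist(x,0)^{2-d-k},\qquad k\geq1 .
\end{equation}
Hence $|\eta*\nabla G_L|\lesssim(1+\dist(\cdot,0))^{1-d}$. Since $d\geq3$, this kernel is bounded and square integrable, uniformly in $L$. Rosenthal's inequality shows that $\eta*(\mu-P)$ and $\nabla\Delta^{-1}\eta*(\mu-P)$ have bounded moments of all orders at every point. By \eqref{elliptic}, $\tn{\nabla h}_p+\tn{D^2h}_p\lesssim1$ for all $p$. Set
\[
H(y)=1+\sup_{y'\in\R^d}\frac{|\nabla h(y')|}{(1+|y-y'|)^{1/2}} .
\]
For $p>2d$, bound the $p$th power of this supremum by a sum over unit cubes, and use Morrey's inequality on each cube. This gives
\begin{equation}\label{Hbound}
\tn{H}_p\lesssim1,\qquad |h(y)-h(y')|\leq H(y)(1+|y-y'|)^{3/2}.
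\end{equation}

\medskip\noindent\emph{The remainder.}
Let $g$ be smooth with mean zero, and let $a$ be as in \eqref{elliptic}. Applying \eqref{taylor} to $\eta*a$ gives
\[
\int_\Lambda gw=\cE(a,\varphi)-(\mu-P)(\eta*a)=\cE(a-\eta*a,\varphi)-M(\eta*D^2a).
\]
Since $\|\nabla a-\eta*\nabla a\|_{p'}\lesssim\|D^2a\|_{p'}\lesssim\|g\|_{p'}$, duality yields
\begin{equation}\label{wbound}
\|w\|_p\lesssim\|v\|_p+\|\eta*|M|\|_p,\qquad 1<p<\infty .
\end{equation}
Let $T^s=(1-s)T+sT_n$. The map $T_n$ is monotone and $T$ is strongly monotone, so $(1-s)|y-y'|\lesssim|T^sy-T^sy'|$. As $T$ is Lipschitz, it follows that $s|T_ny-T_ny'|\lesssim|T^sy-T^sy'|$. Use the first bound for $s\leq1/2$ and the second for $s\geq1/2$. For a suitable constant $C_0$,
\[
Q\{y'\in\R^d:|T^sy'-T^sy|\leq2\}\lesssim\nu(y):=\mu(B(T_ny,C_0)).
\]
Here $\nu\geq1$, and $\tn{\nu}_p^p\lesssim\E\,\mu(B(x_1,C_0))^p\lesssim1$ because $T_n$ pushes $Q$ to $\mu$. By H\"older's inequality,
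\[
\Big(\int\eta(x-T^sy)|v(y)|^2\,dQ(y)\Big)^p\lesssim\int\eta(x-T^sy)\,\nu(y)^{p-1}|v(y)|^{2p}\,dQ(y).
\]
Integrating in $x$ and $s$, we obtain
\begin{equation}\label{Mbound}
\|\eta*|M|\|_p\lesssim\|\nu|v|^2\|_p .
\end{equation}

\medskip\noindent\emph{The comparison.}
Fix $m\geq2$. For $d\geq3$ and every $p\geq1$, the Wasserstein distance $W_p$ between the uniform law on the unit cube and its empirical measure satisfies $\E W_p^p\lesssim n^{-p/d}$ \cite{GT,Le}. The same holds for $P$, which is a Lipschitz image of the uniform law. Composing the corresponding transport map with $T$, we get a map $S$ from $Q$ to $\mu$ with $\tn{S-T}_{4m}\lesssim1$.

With $^*$ denoting the Legendre transform, put
\[
c(x,y)=\psi(y)+\psi^*(x)-x\cdot y,\qquad \chi=\psi^*-\psi_n^*-h\circ T^{-1}.
\]
Then $c(x,y)\asymp|x-Ty|^2$ and $\chi$ is periodic. The inequality $\psi_n(y)+\psi_n^*(x)\geq x\cdot y$ reads
\[
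\chi(x)\leq w(y)+c(x,y)+h(y)-h(T^{-1}x),
\]
with equality when $x=T_ny$. By \eqref{Hbound} and Young's inequality, there are constants $c_1,C_1>0$ such that
\[
\chi\circ T_n\geq w-U+c_1|v|^2,\qquad \chi\circ S\leq w+U,\qquad\text{where }U=C_1(H^4+|S-T|^2).
\]
The functions $\chi\circ T_n$ and $\chi\circ S$ have the same distribution under $Q$. For the increasing function $\Phi(t)=|t|^{m-1}t$, it follows that
\[
\int_\Lambda\big[\Phi(w-U+c_1|v|^2)-\Phi(w-U)\big]dQ\leq\int_\Lambda\big[\Phi(w+U)-\Phi(w-U)\big]dQ .
\]
We have $\Phi(t+u)-\Phi(t)\geq2^{1-m}u^m$ for $u\geq0$, and the integrand on the right is $\lesssim|w|^{m-1}U+U^m$. Let $V=\tn{|v|^2}_m$, which is finite because $|v|\lesssim L$. Taking expectations and using H\"older's inequality,
\[
V^m\lesssim\tn{w}_{m-1/2}^{m-1}\tn{U}_{2m-1}+\tn{U}_m^m\lesssim\tn{w}_{m-1/2}^{m-1}+1 .
\]
By \eqref{wbound}, \eqref{Mbound} and H\"older's inequality again, $\tn{w}_{m-1/2}\lesssim1+V$. Thus $V^m\lesssim(1+V)^{m-1}$, and so $V\lesssim1$. Since $m$ is arbitrary, this and \eqref{Mbound} prove the proposition.\qed

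\subsection{Proof of the main estimate (Theorem \ref{core})}\label{core proof}

Let $(x_i)$ enumerate all periodic copies of the sample points in $\R^d$. We call them atoms, and write $\sum_{i\leq n}$ for a sum over one representative of each. Put $y_i=T^{-1}x_i$. We have
\begin{equation}\label{laguerre}
\psi_n(y)=\max_i\{x_i\cdot y-|x_i|^2/2+\omega_i\}
\end{equation}
with periodic weights $\omega_i$. The cell $C_i$ on which the $i$th term is maximal is a compact convex polytope with $Q(C_i)=1$.

Write $i\sim j$ if $C_i$ and $C_j$ share a facet $\Sigma_{ij}$. An \emph{edge} $e$ is such a pair, taken modulo translation by periods and given a fixed orientation $(i,j)$. Put $|e|=|x_i-x_j|$, $d\sigma=\rho\,d\mathcal H^{d-1}$ and $\sigma_e=\sigma(\Sigma_{ij})$. For periodic families of functions $u=(u_i)$ and $u'=(u_i')$, define
\begin{equation}\label{form}
\begin{split}
[u,u']&=\sum_{e=(i,j)}\frac1{|e|}\int_{\Sigma_{ij}}(u_i-u_j)(u_i'-u_j')\,d\sigma\\
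&=\sum_{i\leq n}\sum_{j\sim i}\frac1{|x_i-x_j|}\int_{\Sigma_{ij}}(u_i-u_j)\,u_i'\,d\sigma .
\end{split}
\end{equation}
Lemma \ref{geometry} provides local length scales $\ell_i\geq1$. We put $\ell_e=\ell_i$ for $e=(i,j)$. Below, $C$ denotes an exponent depending only on $d$, which may increase from line to line.

We shall bound the quantity $\Gamma(F(z))$ in the variance inequality of Lemma \ref{poincare}. In Steps 1--3 we fix $z$ and suppress it from the notation.

\medskip\noindent\emph{Step 1: the derivative.}
Put $q_i=q(x_i,\cdot)$, and let $\kappa=(\kappa_i)$ minimize $[q-\kappa,q-\kappa]$ among periodic families of constants. By Lemma \ref{derivative}, for all periodic families of vectors $\zeta_i$ and constants $c_i$,
\begin{equation}\label{dF}
\sum_{i\leq n}\nabla_iF\cdot\zeta_i=\sum_{i\leq n}\zeta_i\cdot\int_{C_i}\nabla_xq(x_i,y)\,dQ+[q-\kappa,l],\qquad l_i(y)=c_i+\zeta_i\cdot(y-y_i).
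\end{equation}
Define
\[
b_i=\sup\{|\nabla_xq(x,y)|:y\in C_i,\ |x-x_i|\leq3\ell_i\}.
\]
By Lemma \ref{geometry}(i), $|q_i-q_j|\leq|x_i-x_j|\,b_i$ on $\Sigma_{ij}$. For $e=(i,j)$ put
\[
\beta_e=(\sigma_e|e|)^{-1/2}\int_{\Sigma_{ij}}(q_i-q_j)\,d\sigma,\qquad t_e=(\sigma_e/|e|)^{1/2}(\kappa_i-\kappa_j).
\]
Up to a term not involving $\kappa$, we have $[q-\kappa,q-\kappa]=\sum_e(\beta_e-t_e)^2$. Therefore
\begin{equation}\label{projection}
t=\Pi\beta,\qquad|\beta_e|\leq(\sigma_e|e|)^{1/2}b_i\lesssim\ell_i^{d/2}b_i ,
\end{equation}
where $\Pi$ is an orthogonal projection on the Euclidean space indexed by the edges. The matrix $\Pi$ depends on the sample but not on $q$.

\medskip\noindent\emph{Step 2: the weak norm of the derivative.}
Let $g$ belong to the class $\cT$ of Lemma \ref{poincare}. In \eqref{dF} take $\zeta_i=\nabla g(y_i)$ and $c_i=g(y_i)$, so that $l_i$ is the tangent plane of $g$ at $y_i$. The derivative in $y'$ of $g(y')+\nabla g(y')\cdot(y-y')$ is $D^2g(y')(y-y')$. Hence, for a suitable constant $C_2$,
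\[
|l_i-l_j|\lesssim|e|\,\ell_i\sup_{B(y_i,C_2\ell_i)}|D^2g|\qquad\text{on }\Sigma_{ij}.
\]
The factor $|e|$ cancels the denominator in \eqref{form}. Moreover,
\[
\int_{\Sigma_{ij}}|q_i-q_j-\kappa_i+\kappa_j|\,d\sigma\leq\sigma_e|e|\,b_i+(\sigma_e|e|)^{1/2}|t_e|\lesssim\ell_i^d(b_i+|t_e|).
\]
Each atom $x_i$ has $O(\ell_i^d)$ neighbours. The Cauchy--Schwarz inequality and Lemma \ref{geometry}(iii), applied to $D^2g$, give
\[
[q-\kappa,l]^2\lesssim\sum_{i\leq n}\ell_i^Cb_i^2+\sum_e\ell_e^Ct_e^2 .
\]

The first term on the right of \eqref{dF} is at most $\sum_{i\leq n}b_i|\nabla g(y_i)|$ in absolute value. Let $\theta=2d/(d+2)$, whose conjugate exponent is $\theta'=2d/(d-2)$. Derivatives of $g$ have mean zero, so the scale-invariant Sobolev inequality gives $\int_\Lambda|D^kg|^{\theta'}\lesssim1$ for $1\leq k\leq d+1$. By H\"older's inequality and Lemma \ref{geometry}(iii), this term is $\lesssim(\sum_{i\leq n}\ell_i^Cb_i^\theta)^{1/\theta}$. Since $\theta\leq2$, we have shown that
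\begin{equation}\label{Xi}
\sup_{g\in\cT}\Big(\sum_{i\leq n}\nabla_iF\cdot\nabla g(y_i)\Big)^2\lesssim\Xi:=\Big(\sum_{i\leq n}\ell_i^Cb_i^\theta\Big)^{2/\theta}+\sum_e\ell_e^Ct_e^2 .
\end{equation}

\medskip\noindent\emph{Step 3: the $\ell_2$ norm of the derivative.}
For $i\sim j$ define the current
\[
I_{ij}=\sigma(\Sigma_{ij})\,\frac{\kappa_i-\kappa_j}{|x_i-x_j|}.
\]
Apply \eqref{dF} with $c=0$ and with $\zeta$ supported on the copies of a single atom. This gives
\begin{equation}\label{single}
|\nabla_iF|\lesssim\ell_i^db_i+\ell_i\sum_{j\sim i}|I_{ij}| .
\end{equation}
The current through $e$ has absolute value $(\sigma_e/|e|)^{1/2}|t_e|$. This bound is useful only if $e$ is not too short. For short edges we use the Euler equation for $\kappa$:
\begin{equation}\label{kirchhoff}
\Big|\sum_{j\sim i}I_{ij}\Big|=\Big|\sum_{j\sim i}\frac1{|x_i-x_j|}\int_{\Sigma_{ij}}(q_i-q_j)\,d\sigma\Big|\lesssim\ell_i^{d-1}b_i .
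\end{equation}

Fix $i\sim j$. Let $N\lesssim\ell_i^d$ be the number of atoms in $B(x_i,1)$. Let $\mathcal K$ be the set of atoms that can be reached from $x_i$ by steps between atoms, each shorter than $1/N$. Such a chain contains at most $N$ distinct atoms, so $\mathcal K\subset B(x_i,1)$. Every edge leaving $\mathcal K$ has length at least $1/N$, and so carries a current $\lesssim\ell_i^d|t_e|$. This deals with the case $j\notin\mathcal K$.

Suppose that $j\in\mathcal K$ and $\kappa_i>\kappa_j$, the opposite sign being symmetric. Let $\mathcal K^+=\{k\in\mathcal K:\kappa_k\geq\kappa_i\}$ and add up the net currents out of the atoms of $\mathcal K^+$. Currents within $\mathcal K^+$ cancel. Those from $\mathcal K^+$ to $\mathcal K\setminus\mathcal K^+$ are positive and include $I_{ij}$. All the others leave $\mathcal K$. By \eqref{kirchhoff}, in every case
\[
|I_{ij}|\lesssim\ell_i^d\sum_{k:\,|x_k-x_i|\leq1}\Big(b_k+\sum_{e\ni k}|t_e|\Big).
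\]
Insert this into \eqref{single}, square, and sum over $i\leq n$. By Lemma \ref{geometry}(i), the lengths $\ell$ that occur together are comparable, and all multiplicities are bounded by powers of them. Hence $\sum_{i\leq n}|\nabla_iF|^2\lesssim\Xi$, and therefore
\begin{equation}\label{Gamma}
\Gamma(F(z))\lesssim\Xi(z).
\end{equation}

Since $\ell_i\lesssim L$, this also shows that $\nabla F$ is bounded for fixed $n$. The function $F$ is bounded, and it is $C^1$ off the set where two sample points coincide. That set has codimension $d$ and is missed by almost every line parallel to a coordinate axis. Thus $F\in H^1(\Lambda^n)$, and Lemma \ref{poincare} applies.

\medskip\noindent\emph{Step 4: removing the weights.}
It remains to show that $\tn{\Xi}_m\lesssim r^{d+2}$ for every $m\geq1$. By \eqref{local},
\[
b_i(z)\lesssim\ell_i^2\,1_i(z),\qquad 1_i(z):=1\{\dist(x_i,z)\leq r+7\ell_i\}.
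\]
By Lemma \ref{geometry}(iv), the first term of $\Xi$ has $\tn{\cdot}_m$ norm $\lesssim r^{2d/\theta}=r^{d+2}$. Since $\Pi$ is a contraction, the same lemma and \eqref{projection} give
\begin{equation}\label{energy}
\tn{\textstyle\sum_et_e^2}_m\leq\tn{\textstyle\sum_e\beta_e^2}_m\lesssim r^d\qquad\text{for all }m\geq1 .
\end{equation}

We must exclude that this energy sits on distant edges with large $\ell_e$. We do so by averaging over $z$. Write $1_e=1_i$ for $e=(i,j)$. Lemma \ref{geometry}(i) and (ii) give $\sum_e\ell_e^{-2d-1}1_e(z)\lesssim r^d$. By \eqref{projection} and the Cauchy--Schwarz inequality,
\[
t_e(z)^2\lesssim r^d\sum_{e'}\Pi_{ee'}^2\,\ell_{e'}^{3d+5}\,1_{e'}(z).
\]
Now $\int_\Lambda1_{e'}(z)\,dz\lesssim r^d\ell_{e'}^d$, and each row and column of $\Pi$ has Euclidean norm at most one. For every $\alpha>0$ it follows that
\[
\int_\Lambda\sum_e\ell_e^\alpha t_e(z)^2\,dz\lesssim r^{2d}\sum_{e,e'}\Pi_{ee'}^2\,\ell_e^\alpha\ell_{e'}^{4d+5}\leq r^{2d}\sum_e\big(\ell_e^{2\alpha}+\ell_e^{8d+10}\big).
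\]
The last sum has expectation $O(n)$ by Lemma \ref{geometry}(i) and (iv). Hence
\begin{equation}\label{crude}
\tn{\textstyle\sum_e\ell_e^\alpha t_e^2}_1\lesssim r^{2d}\qquad\text{for all }\alpha>0 .
\end{equation}
The power of $r$ does not depend on $\alpha$, so we can interpolate. Let $k\geq\max(2m,d)$. By H\"older's inequality,
\[
\sum_e\ell_e^Ct_e^2\leq\Big(\sum_et_e^2\Big)^{1-1/k}\Big(\sum_e\ell_e^{Ck}t_e^2\Big)^{1/k}.
\]
Bound both factors in $\tn{\cdot}_{2m}$, using \eqref{energy} and \eqref{crude}. This gives $\tn{\sum_e\ell_e^Ct_e^2}_m\lesssim r^{d+d/k}\leq r^{d+1}$, and so $\tn{\Xi}_m\lesssim r^{d+2}$. Finally, apply Lemma \ref{poincare} for each $z$, use \eqref{Gamma}, and average over $z$.\qed

\subsection{Proofs of the central limit results (Theorems \ref{plan} and \ref{map})}\label{macro proofs}

In this subsection we use the original units, still with $L=n^{1/d}$.

\begin{proof}[Proof of Theorem \ref{plan}]
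Write $a=a_q$ and $f(y)=\nabla_xq(Ty,y)$, and set
\[
\tilde q(x,y)=q(x,y)-q(Ty,y)-a(x)+a(Ty)-\big(f(y)-\nabla a(Ty)\big)\cdot(x-Ty).
\]
The last term has integral zero under $\pi_n$, by \eqref{influence} with $u=\varphi$. Therefore
\[
\pi_n(q)-\pi(q)-(P_n-P)(a)=\pi_n(\tilde q).
\]
We have $\tilde q(Ty,y)=0$ and $|\nabla_x\tilde q(x,y)|\lesssim|x-Ty|$. The bound on the bias follows from Proposition \ref{moments}.

Up to a constant factor, $L^2\tilde q(x/L,y/L)$ satisfies \eqref{local} for every $z$, with $r=\sqrt d\,L$. Its integral under the microscopic plan is $nL^2\pi_n(\tilde q)$. By Theorem \ref{core},
\[
(\E|\pi_n(\tilde q)-\E\pi_n(\tilde q)|^p)^{1/p}\lesssim\frac{L^{d/2+1}}{nL^2}=n^{-1/2-1/d}.
\]
The remaining claims follow from the central limit theorem for the bounded variables $a(X_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{map}]
Put $\bar M=M-\E M$. By \eqref{decomp}, the remainder in the theorem is
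\[
\mathcal R=v-\E v-\nabla\cG(P_n-P)=-\nabla\cG\Div\Div\bar M .
\]
We use the second expression at frequencies below $L$, and the first at frequencies above $L$.

Let $M_L$ be the microscopic version of $M$. For $\epsilon\leq1/12$ and $r=\epsilon L$, we have $\eta_\epsilon*M(x)=L^{-2}\,\eta_r*M_L(Lx)$. If $r\geq1$, Theorem \ref{core} gives $\tn{\eta_r*(M_L-\E M_L)}_2\lesssim r^{1-d/2}$. If $r<1$, then
\[
(\eta_r*|M_L|)(x)^2\lesssim r^{-d}\int\eta_r(x-x')\,|M_L|(B(x',2))\,d|M_L|(x').
\]
Integrating in $x$ shows that
\[
\|\eta_r*|M_L|\|_2\lesssim r^{-d/2}\big\||M_L|(B(\cdot,3))\big\|_2\lesssim r^{-d/2}\|\eta*|M_L|\|_2,
\]
and Proposition \ref{moments} applies. For $\epsilon=2^{-j}/12$, the Fourier coefficients of $\eta_\epsilon$ are at least $1/2$ on the range of $\Delta_j$. The two cases together give
\begin{equation}\label{blocks}
(\E\|\Delta_j\bar M\|_2^2)^{1/2}\lesssim L^{-2}(2^j/L)^{d/2-1}(1+2^j/L),\qquad j\geq1 .
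\end{equation}
The operator $\nabla\cG\Div\Div$ maps $H^s$ to $H^{s-1}$ for all $s$. Let $j_n=\lfloor\log_2L\rfloor$. By \eqref{blocks} and \eqref{diagonal} with $N=d$,
\[
\E\|\Delta_j\mathcal R\|_2^2\lesssim 2^{2j}L^{-4}(2^j/L)^{d-2}=n^{-1}2^{j(d-2)}(2^j/L)^2,\qquad j\leq j_n .
\]
The low frequencies therefore contribute at most a constant times $\sum_{j\leq j_n}j^{-2\delta}4^{j-j_n}\lesssim j_n^{-2\delta}$ to $n\E\|\mathcal R\|_{H^{1-d/2,\delta}}^2$.

At frequencies $j>j_n$, the term $v-\E v$ contributes at most a constant times
\[
n\,L^{2-d}j_n^{-2\delta}\,\E\|v\|_2^2\lesssim j_n^{-2\delta},
\]
by Proposition \ref{moments}. Also $n\E\|\Delta_j(P_n-P)\|_2^2\lesssim2^{jd}$. By \eqref{diagonal}, the linear term contributes at most a constant times $\sum_{j>j_n}j^{-2\delta}$. All three contributions tend to zero, which proves the first assertion.

For $\delta>1/2$, the Dirac masses form a bounded subset of $H^{-d/2,\delta}$. The central limit theorem in Hilbert space shows that $\sqrt n(P_n-P)\to\BB$ in law there. The second assertion follows by continuity of $\nabla\cG$.

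Finally, suppose that the sequence were tight in $H^{1-d/2,\delta}$ for some $\delta\leq1/2$. Then $\nabla\cG\BB$ would be a Gaussian element of that space, and so would have a finite second moment. Since $\BB=-T_\#\Div(A\nabla\cG\BB)$, this would give $\E\|\BB\|_{H^{-d/2,\delta}}^2<\infty$. But $\E|\hat\BB(k)|^2=1-|\hat P(k)|^2\to1$ as $|k|\to\infty$, so this series diverges.
\end{proof}

\subsection{The displacement field}

\begin{proof}[Proof of Proposition \ref{linearization}]
Here $T$ is the identity, and the law of the sample is invariant under translations. If $q_z(x,y)=q(x-z,y-z)$, then the law of $F(z)$ does not depend on $z$. Theorem \ref{core} thus bounds the centred moments of $\pi_n(q)$ itself.

The field $f_r-\nabla g_r$ is divergence free, and so is orthogonal to $v=\nabla\varphi$. By \eqref{taylor},
\[
J(f_r)-\mu(g_r)=\pi_n(q)-M(D^2g_r),\qquad q(x,y)=(f_r(x)-f_r(y))\cdot(x-y).
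\]
The left side has expectation zero. Indeed $g_r$ has mean zero, and $\E J$ is a translation-invariant vector measure with total mass $\E\int_\Lambda v=0$. It therefore suffices to bound the centred moments of the two terms on the right.

Up to a constant factor, $rq$ satisfies \eqref{local} at $z=0$. The first term thus contributes $O(r^{d/2})$. For the second term, \eqref{green} gives
\begin{equation}\label{gdecay}
|D^kg_r(x)|\lesssim r^{1-k}\big(1+\dist(x,0)/r\big)^{1-d-k},\qquad k\geq0 .
\end{equation}
Using a dyadic partition of unity, write $D^2g_r=\sum_{j\geq0}B^{(j)}$. Here $B^{(j)}$ is supported in $\{\dist(\cdot,0)\leq2^{j+1}r\}$ and $|B^{(j)}|+|\nabla B^{(j)}|\lesssim r^{-1}2^{-j(d+1)}$. By Theorem \ref{core}, the second term contributes at most a constant times
\[
\sum_{j\geq0}r^{-1}2^{-j(d+1)}(2^jr)^{d/2+1}\lesssim r^{d/2}.
\]

Finally, \eqref{gdecay} gives $\sup|g_r|\lesssim r$ and $\int_\Lambda g_r^2\lesssim r^{d+2}$. The bound on $\mu(g_r)$ follows from Rosenthal's inequality.
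\end{proof}

\begin{proof}[Proof of Theorem \ref{GFF}]
Write $Z=Z^{R,K}$ and pass to microscopic units, in which $L=RK$. Then
\[
Z(f)=-R^{-d/2-1}J(f_R).
\]
Fix a test field $f$. After a fixed dilation, Proposition \ref{linearization} applies for large $K$. It shows that $Z(f)+R^{-d/2-1}\mu(g_R)\to0$ in probability. The variable $R^{-d/2-1}\mu(g_R)$ is a sum of independent centred terms, each of size $O(R^{-d/2})$. By Parseval's identity its variance is
\[
K^{-d}\sum_{\xi\in K^{-1}\Z^d\setminus\{0\}}\frac{|\xi\cdot\hat f(\xi)|^2}{4\pi^2|\xi|^4}.
\]
This Riemann sum converges to $\|\Delta^{-1}\Div f\|_{L^2(\R^d)}^2$, because $\hat f$ decays rapidly and $|\xi|^{-2}$ is locally integrable. By Lindeberg's theorem and linearity in $f$, the finite-dimensional distributions of $Z$ converge to those of the curl-free Gaussian free field.

For the moments we use the following deterministic inequality from \cite[Section 2.2]{GH}. For non-integer $\gamma>0$ and large $\varrho$,
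\begin{equation}\label{criterion}
\|Z\|_{W^{-\gamma,p}(B_\varrho)}^p\lesssim\int_0^1\epsilon^{p\gamma}\,Y_\epsilon\,\frac{d\epsilon}\epsilon,\qquad Y_\epsilon=\int_{B_{2\varrho}}|\eta_\epsilon*Z|^p .
\end{equation}
We claim that $(\E Y_\epsilon^m)^{1/m}\lesssim\epsilon^{-d(p-1)}$ for every $m\geq1$ and $\epsilon\leq1$. Put $r=\epsilon R$, so that $\eta_\epsilon*Z(x)=-R^{d/2-1}\,\eta_r*J(Rx)$.

If $r\geq1$, Proposition \ref{linearization} bounds every moment norm of $\eta_\epsilon*Z(x)$ by a constant times $\epsilon^{1-d/2}$. The claim follows, since $p(d/2-1)\leq d(p-1)$.

If $r<1$, note that $J$ is a sum of vector masses of size $O(\ell_i)$ placed at the atoms $x_i$. By Lemma \ref{geometry}(i),
\[
|\eta_r*J(x)|^p\lesssim r^{-dp}\sum_{i:\,|x_i-x|\leq r}\ell_i^{(d+1)p}.
\]
Consequently
\[
Y_\epsilon\lesssim R^{p(d/2-1)}(\epsilon R)^{-d(p-1)}\,R^{-d}\sum_{i:\,|x_i|\leq3\varrho R}\ell_i^{(d+1)p}.
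\]
The claim now follows from Lemma \ref{geometry}(iv), translation invariance, and the same inequality between the exponents.

Since $p\gamma>d(p-1)$, Minkowski's inequality in \eqref{criterion} bounds all moments of the norm. Given $\gamma$ and $\varrho$ as in the theorem, apply this with a non-integer $\gamma'\in(d(1-1/p),\gamma)$ and a larger ball. The resulting space maps compactly into $W^{-\gamma,p}(B_\varrho)$. This gives both the stated moment bounds and tightness, and the limit has already been identified.
\end{proof}

\section{Technical facts and results}\label{technical}

All statements in this section are in microscopic units.

\subsection{A variance inequality with a weak norm}

The usual Poincar\'e inequality on $\Lambda^n$ loses a factor $L^2$, which comes from the low frequencies. For symmetric functions we can avoid this loss. We begin with an inequality of Hardy type. Let $\cF_k$ be the $\sigma$-field generated by $x_1,\dots,x_k$.

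\begin{lemma}\label{hardy}
Let $W_i=W(x_i;(x_j)_{j\neq i})$ for $i\leq n$, where $W$ is square integrable and symmetric in its last $n-1$ arguments. Put $\bar W=n^{-1}\sum_{i\leq n}W_i$. Then
\[
\sum_{k=0}^{n-1}\E\big(\E[W_{k+1}-\bar W\mid\cF_k]\big)^2\leq\E W_1^2 .
\]
\end{lemma}

\begin{proof}
Let $V_i=W_i-\bar W$, with Hoeffding decomposition $V_i=\sum_SV_{i,S}$ over the subsets $S$ of $\{1,\dots,n\}$. Fix $S$ with $|S|=m$. By symmetry, $V_{i,S}$ is the same function for all $i\notin S$. Let $\alpha_m$ be its second moment, so that $\alpha_0=0$. Let $\alpha_m'$ be the common second moment of $V_{i,S}$ for $i\in S$.

Since $\sum_iV_{i,S}=0$, the triangle inequality gives $(n-m)^2\alpha_m\leq m^2\alpha_m'$. Hence
\[
\E W_1^2\geq\E V_1^2\geq\sum_{m=1}^{n-1}\left[\binom{n-1}m\alpha_m+\binom{n-1}{m-1}\alpha_m'\right]\geq\sum_{m=1}^{n-1}\frac nm\binom{n-1}m\alpha_m .
\]
The sum in the statement equals
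\[
\sum_{m=1}^{n-1}\alpha_m\sum_{k=0}^{n-1}\binom km=\sum_{m=1}^{n-1}\frac n{m+1}\binom{n-1}m\alpha_m,
\]
which is no larger.
\end{proof}

Let $\cT$ be the set of smooth periodic $g$ with $\sum_{k=2}^{d+2}\int_\Lambda|D^kg|^2\leq1$. The integrals here are not normalized. Recalling that $y_i=T^{-1}x_i$, define
\[
\Gamma(F)=\sum_{i\leq n}|\nabla_iF|^2+\sup_{g\in\cT}\Big(\sum_{i\leq n}\nabla_iF\cdot\nabla g(y_i)\Big)^2 .
\]

\begin{lemma}\label{poincare}
Let $F\in H^1(\Lambda^n)$ be bounded and symmetric. For $m=1,2,4,8,\dots$,
\[
\E(F-\E F)^{2m}\lesssim\E\,\Gamma(F)^m .
\]
\end{lemma}

\begin{proof}
The form $(a,f)\mapsto\cE(a,f\circ T)=\int_\Lambda\nabla a\cdot(D^2\psi\circ T^{-1})\nabla f\,dP$ is symmetric and uniformly elliptic. Let $(\phi_j)_{j\geq1}$ be its non-constant eigenfunctions, orthonormal in $L^2(P)$, with eigenvalues $\lambda_j>0$. Recall that $P$ has mass $n$. Put $g_j=\phi_j\circ T$. For $k\geq1$,
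\begin{equation}\label{spectral}
\int_\Lambda\Big|D^k\sum_jc_jg_j\Big|^2\lesssim\sum_j\lambda_j^kc_j^2 .
\end{equation}
On the unit torus this follows from elliptic regularity and the spectral gap, and both sides scale in the same way under dilation.

Mean-zero periodic functions satisfy the scale-invariant Gagliardo--Nirenberg inequality $\sup|u|^4\lesssim\int_\Lambda|u|^2\int_\Lambda|D^du|^2$. Apply it to $u=\nabla\sum_{\lambda_j\leq\lambda}c_jg_j$, use \eqref{spectral}, and optimize over $c$. This gives $\sum_{\lambda_j\leq\lambda}|\nabla g_j(y)|^2\lesssim\lambda^{d/2+1}$ for all $y$. Summing over dyadic $\lambda\leq1$ and using $d\geq3$,
\begin{equation}\label{weyl}
\sup_y\sum_{\lambda_j\leq1}\lambda_j^{-2}|\nabla g_j(y)|^2\lesssim1 .
\end{equation}

Let $F_k(x)=\E[F\mid\cF_k,\,x_{k+1}=x]$ and $F_{k,j}=\int_\Lambda F_k\phi_j\,dP$. By orthogonality of martingale increments,
\[
\Var F=\frac1n\sum_{k=0}^{n-1}\sum_{j\geq1}\E F_{k,j}^2 .
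\]
For the high frequencies,
\[
\frac1n\sum_{\lambda_j>1}\E F_{k,j}^2\lesssim\frac1n\,\E\int_\Lambda|\nabla F_k|^2\,dP\leq\E|\nabla_{k+1}F|^2 .
\]
For the low frequencies put $W_i^j=\nabla_iF\cdot\nabla g_j(y_i)$. The eigenvalue equation gives
\[
\lambda_jF_{k,j}=\cE(F_k,g_j)=n\,\E[W_{k+1}^j\mid\cF_k].
\]
Write $W_{k+1}^j=\bar W^j+(W_{k+1}^j-\bar W^j)$. Jensen's inequality for the first part and Lemma \ref{hardy} for the second yield
\[
\frac1n\sum_{k=0}^{n-1}\sum_{\lambda_j\leq1}\E F_{k,j}^2\leq2\,\E\sum_{\lambda_j\leq1}\lambda_j^{-2}\Big(\sum_{i\leq n}W_i^j\Big)^2+2n\,\E\sum_{\lambda_j\leq1}\lambda_j^{-2}(W_1^j)^2 .
\]
By \eqref{weyl}, the second term is $\lesssim n\E|\nabla_1F|^2$. The sum in the first term is the supremum of $(\sum_{i\leq n}\nabla_iF\cdot\nabla g(y_i))^2$ over $g=\sum_{\lambda_j\leq1}c_j\lambda_j^{-1}g_j$ with $\sum_jc_j^2\leq1$. By \eqref{spectral}, these functions lie in a fixed multiple of $\cT$. This proves the case $m=1$.

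For even $m$, assume that $\E F=0$ and apply the case $m=1$ to $F^m$. Since $\Gamma(F^m)=m^2F^{2m-2}\Gamma(F)$,
\[
\E F^{2m}\lesssim(\E F^m)^2+(\E F^{2m})^{1-1/m}(\E\,\Gamma(F)^m)^{1/m}.
\]
Young's inequality and induction over powers of two complete the proof.
\end{proof}

\subsection{Geometry of the cells}

With the notation of Section \ref{core proof}, define
\[
\ell(x)=\sup_i\sup_{y\in C_i}\Big(1+|x_i-Ty|-\tfrac1{10}|Ty-x|\Big),\qquad\ell_i=\ell(x_i).
\]
The function $\ell$ is periodic and $\frac1{10}$-Lipschitz, and $1\leq\ell\lesssim L$.

\begin{lemma}\label{geometry}
Fix $C_2>0$, $\alpha>0$ and $m\geq1$, and let $r\geq1$.
\begin{enumerate}
\item[(i)] We have $T(C_i)\subset B(x_i,2\ell_i)$ and $\sigma(\partial C_i)\lesssim\ell_i^{d-1}$. The ball $B(x_i,3\ell_i)$ contains all neighbours of $x_i$, and it contains $O(\ell_i^d)$ atoms. On this ball, $\ell_i/2\leq\ell\leq2\ell_i$.
\item[(ii)] For every $z\in\R^d$, $\ \sum_i\ell_i^{-d-1}1\{|x_i-z|\leq r+C_2\ell_i\}\lesssim r^d$.
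\item[(iii)] For smooth periodic $u$ and $p\geq2$,
\[
\sum_{i\leq n}\ell_i^{-d-1}\sup_{B(y_i,C_2\ell_i)}|u|^p\lesssim\sum_{k=0}^d\int_\Lambda|D^ku|^p .
\]
\item[(iv)] We have $\E\sum_{i\leq n}\ell_i^\alpha\lesssim n$ and
\[
\tn{\textstyle\sum_{i\leq n}\ell_i^\alpha\,1\{\dist(x_i,\cdot)\leq r+C_2\ell_i\}}_m\lesssim r^d .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $y\in C_i$, the definition gives $|x_i-Ty|\leq\frac{10}9\ell_i$. If also $y\in C_j$, it gives $|x_j-Ty|\leq\ell_i+\frac1{10}|x_i-Ty|\leq\frac{10}9\ell_i$, so that $|x_i-x_j|\leq3\ell_i$. The cell $C_i$ is convex with diameter $O(\ell_i)$, which bounds its surface area. The bounds on $\ell$ follow from its Lipschitz constant. For the atoms $x_j$ in $B(x_i,3\ell_i)$, the sets $T(C_j)$ lie in $B(x_i,7\ell_i)$. They have $P$-mass one and overlap only in null sets, which bounds their number.

(ii) The same volume argument shows that $O((r+2^k)^d)$ of the non-zero terms have $2^k\leq\ell_i<2^{k+1}$. Sum over $k\geq0$.

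(iii) By the Sobolev embedding on unit balls, the supremum is bounded by a constant times the integral of $\sum_{k\leq d}|D^ku|^p$ over $B(y_i,C_2\ell_i+1)$. Exchange the sum and the integral, and use (ii) with $r=1$ together with the Lipschitz bound on $T$.

(iv) Let $v^*(y)=1+\operatorname{ess\,sup}_{B(y,1)}|v|$. The function $\varphi$ becomes convex after adding a fixed multiple of $|\cdot-y|^2$. The interior gradient bound for convex functions therefore gives $v^*(y)\lesssim1+\int_{B(y,3)}|v|$. By Proposition \ref{moments}, $\tn{v^*}_p\lesssim1$ for all $p$.

Suppose that the supremum defining $\ell(x)$ is attained at $y_0\in C_i$. Since $\ell(x)\geq1$, we have $|Ty_0-x|\leq10|x_i-Ty_0|$. For all $y\in B(y_0,1/2)$ it follows that $\ell(x)\leq v^*(y)$ and $|Ty-x|\leq C_3v^*(y)$, with a constant $C_3$. Hence
\[
\ell(x)^p\lesssim\int_{\R^d}v^*(y)^p\,1\{|Ty-x|\leq C_3v^*(y)\}\,dy,\qquad\text{so that}\qquad\tn{\ell}_p^p\lesssim\tn{v^*}_{p+d}^{p+d}\lesssim1 .
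\]
By (i), $\ell$ is comparable to $\ell_i$ on $T(C_i)$, and these sets have $P$-mass one. This proves the first claim. It also shows that the function in the second claim, evaluated at $z$, is at most a constant times
\[
\int_\Lambda\ell(x)^{\alpha+d+1}\big(1+\dist(x,z)/r\big)^{-d-1}dx .
\]
Young's convolution inequality completes the proof.
\end{proof}

\subsection{Differentiation in the sample points}

The following lemma is a form of the standard calculus for Laguerre cells \cite{GKL,KMT}.

\begin{lemma}\label{derivative}
Let $q$ be jointly periodic and $C^1$. Then $F=\pi_n(q)$ is a symmetric $C^1$ function of $(x_1,\dots,x_n)$ on the set where these points are distinct in $\Lambda$, and \eqref{dF} holds there.
\end{lemma}

\begin{proof}
Regard the atoms and the weights in \eqref{laguerre} as independent parameters. Near the given configuration, each cell is cut out by finitely many half-spaces that depend smoothly on them. For a given cell, the bounding hyperplanes are distinct. Otherwise three of the affine functions in \eqref{laguerre} would agree on a hyperplane. One of them would then be a convex combination of the other two, and its cell would have mass zero.

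Integrals of $C^1$ functions over the cells are therefore $C^1$ in the parameters, and the Leibniz rule applies. If the atoms move with velocities $\zeta_i$ and the weights with velocities $\dot\omega_i$, then the $i$th affine function changes at rate
\[
l_i^0(y)=\dot\omega_i+\zeta_i\cdot(y-x_i).
\]
The facet $\Sigma_{ij}$ moves out of $C_i$ with normal speed $(l_i^0-l_j^0)/|x_i-x_j|$. By \eqref{form}, for any periodic family of constants $c$, the derivative of $\sum_{i\leq n}c_iQ(C_i)$ is $[l^0,c]$.

The graph of adjacent cells is connected, so $[c,c]=0$ only if all the $c_i$ are equal. By the implicit function theorem, the constraints $Q(C_i)=1$ determine the weights, up to a common constant, as $C^1$ functions of the atoms. By uniqueness in the Brenier theorem, these are the optimal weights. For them $[l^0,c]=0$ for all $c$.

The derivative of $F=\sum_{i\leq n}\int_{C_i}q(x_i,y)\,dQ$ is
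\[
\sum_{i\leq n}\zeta_i\cdot\int_{C_i}\nabla_xq(x_i,y)\,dQ+[q,l^0].
\]
Now $[q,l^0]=[q-\kappa,l^0]$, because $[\kappa,l^0]=0$. The family $l-l^0$ consists of periodic constants, and $q-\kappa$ is orthogonal to such families by the choice of $\kappa$. Hence $[q,l^0]=[q-\kappa,l]$, which is \eqref{dF}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AST} L. Ambrosio, F. Stra and D. Trevisan. A PDE approach to a 2-dimensional matching problem. \emph{Probab. Theory Related Fields} 173 (2019).

\bibitem{BGLR} E. del Barrio, A. Gonz\'alez-Sanz, J.-M. Loubes and D. Rodr\'iguez-V\'itores. Distributional limit theory for optimal transport. arXiv:2505.19104.

\bibitem{BL} E. del Barrio and J.-M. Loubes. Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.} 47 (2019).

\bibitem{CLPS} S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro. Scaling hypothesis for the Euclidean bipartite matching problem. \emph{Phys. Rev. E} 90 (2014), 012118.

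\bibitem{CN} I. Castillo and R. Nickl. Nonparametric Bernstein--von Mises theorems in Gaussian white noise. \emph{Ann. Statist.} 41 (2013), 1999--2028.

\bibitem{CGHH} V. Chernozhukov, A. Galichon, M. Hallin and M. Henry. Monge--Kantorovich depth, quantiles, ranks and signs. \emph{Ann. Statist.} 45 (2017).

\bibitem{CE} D. Cordero-Erausquin. Sur le transport de mesures p\'eriodiques. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 329 (1999).

\bibitem{F} S. Feng. Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304.

\bibitem{FM} S. Feng and G. Mordant. Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.

\bibitem{GGM} A. Giunti, C. Gu and J.-C. Mourrat. Quantitative homogenization of interacting particle systems. \emph{Ann. Probab.} 50 (2022).

\bibitem{GO} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39 (2011).

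\bibitem{GH} M. Goldman and M. Huesmann. A fluctuation result for the displacement in the optimal matching problem. \emph{Ann. Probab.} 50 (2022), 1446--1477. Numbering refers to arXiv:2105.02915.

\bibitem{GHO} M. Goldman, M. Huesmann and F. Otto. Quantitative linearization results for the Monge--Amp\`ere equation. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{GKT} M. Goldman, L. Koch and D. Trevisan. Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem. arXiv:2611.25660.

\bibitem{GT} M. Goldman and D. Trevisan. Convergence of asymptotic costs for random Euclidean matching problems. \emph{Probab. Math. Phys.} 2 (2021). arXiv:2009.04128.

\bibitem{GKL} F. de Gournay, J. Kahn and L. Lebrat. Differentiation and regularity of semi-discrete optimal transport with respect to the parameters of the discrete measure. \emph{Numer. Math.} 141 (2019).

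\bibitem{KMT} J. Kitagawa, Q. M\'erigot and B. Thibert. Convergence of a Newton algorithm for semi-discrete optimal transport. \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem{Le} M. Ledoux. On optimal matching of Gaussian samples. \emph{Zap. Nauchn. Sem. POMI} 457 (2017).

\bibitem{MBNW} T. Manole, S. Balakrishnan, J. Niles-Weed and L. Wasserman. Plugin estimation of smooth optimal transport maps. \emph{Ann. Statist.} 52 (2024).

\bibitem{MBNW2} T. Manole, S. Balakrishnan, J. Niles-Weed and L. Wasserman. Central limit theorems for smooth optimal transport maps. arXiv:2312.12407.

\bibitem{Ray} K. Ray. Adaptive Bernstein--von Mises theorems in Gaussian white noise. \emph{Ann. Statist.} 45 (2017). arXiv:1407.3397.

\bibitem{SGK} R. Sadhu, Z. Goldfeld and K. Kato. Stability and statistical inference for semidiscrete optimal transport maps. \emph{Ann. Appl. Probab.} 34 (2024).

\end{thebibliography}

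\end{document}
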